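\documentclass[oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\newcommand{\lxr}{\longrightarrow}
\newcommand{\A}{\mathscr A}
\newcommand{\C}{\mathscr C}
\newcommand{\E}{\mathscr E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Db}{\mathsf{D}^b}
\newcommand{\Dc}{\mathsf{D}^b_{\mathsf{coh}}}
\newcommand{\Dh}{\widehat{\mathsf{D}}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dt}{\otimes^{\mathbb{L}}}
\newcommand{\fa}{\mathfrak{a}}
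\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\coh}{\mathsf{coh}}
\newcommand{\real}{\mathsf{real}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sTor}{\mathcal{T}or}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Prod}{\mathsf{Prod}}

\begin{document}
\title{Realisation functors in complex analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact complex manifold $X$ there is a realisation functor from the bounded derived category of coherent sheaves to the category $\Dc(X)$ of complexes with bounded coherent cohomology. Bondal and Van den Bergh proved that it is an equivalence for surfaces and left the general case open. We translate the question into a property of a large cosilting object and show that the answer is negative in every dimension greater than two. For a very general torus of such a dimension, $\Dc(X)$ is not even equivalent to the bounded derived category of any exact category. In the positive direction, the functor is an equivalence whenever dimension and algebraic dimension differ by at most two on every subvariety of $X$. For K\"ahler threefolds we obtain a complete answer: the functor is an equivalence if and only if the threefold is not simple.
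\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Motivation}
Two triangulated categories are called the derived category of a compact complex manifold $X$. One is $\Db(\coh(X))$, the bounded derived category of the abelian category of coherent sheaves. The other is $\Dc(X)$, whose objects are complexes of arbitrary $\Oc_X$-modules with bounded coherent cohomology. It is the second one that carries direct images, duality and the enhancement by superconnections (\cite{BR}). It has a bounded t-structure with heart $\coh(X)$, and the realisation functor of this t-structure is the natural functor
\[
\real_X\colon \Db(\coh(X))\lxr \Dc(X).
\]
When $X$ is algebraic, $\real_X$ is an equivalence by GAGA. Bondal and Van den Bergh raised the question of whether this holds in the analytic setting, and they proved that it does for surfaces (\cite[Section 5.2]{BV}; see also \cite[Propositions 4.14 and 4.15]{MS}). To our knowledge the question has remained open in every higher dimension. The closest negative result is due to Voisin, who showed that the ideal sheaf of a point on a very general torus of dimension at least three has no finite resolution by vector bundles (\cite[Appendix]{Vo}). Thus complexes of vector bundles do not exhaust $\Dc(X)$, and the question is whether complexes of coherent sheaves do.

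Our approach comes from tilting theory. Psaroudakis and Vit\'oria study non-compact silting and cosilting objects through the hearts of their t-structures, and they show that the realisation functor of a cosilting object is fully faithful exactly when the object is cotilting (\cite[Proposition 5.1]{PV}). The ind-completion of $\Dc(X)$ contains a cosilting object $C_X$ whose heart is the category of ind-coherent sheaves, and the question of Bondal and Van den Bergh becomes the question of whether $C_X$ is cotilting. This has two advantages. The summands of $C_X$ can be moved along holomorphic maps, and the boundedness of $C_X$ gives information about hearts other than $\coh(X)$.

\subsection{The main results in context}
We introduce in Definition \ref{def sparse} a class of complex tori that we call \textit{sparse}. It contains the very general torus of each dimension $n\geq 3$, and every three-dimensional torus without curves or surfaces.\medskip

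\noindent\textbf{Theorem A} (\ref{thm negative}) \textit{Let $X$ and $X'$ be compact connected complex manifolds and $T$ a sparse torus. Let $p\colon X'\lxr X$ and $q\colon X'\lxr T$ be surjective holomorphic maps, with $p$ generically finite.
\begin{enumerate}
\item The functor $\real_X$ is neither full nor essentially surjective.
\item If $q$ is projective, then there is no exact category $\E$ such that $\Dc(X)$ is triangle equivalent to $\Db(\E)$.
\end{enumerate}}\medskip

Already the case $X=X'=T$ answers the question in the negative. Part (ii) shows that neither a different functor nor a different heart can repair the failure. The geometric input is a description of reflexive sheaves on $T$ which is essentially Voisin's, and which rests on the theorem of Bando and Siu (\cite{BS}).

We then ask how far the equivalence does extend. Write $a(Z)$ for the algebraic dimension of a compact irreducible variety $Z$, that is, the transcendence degree of its field of meromorphic functions.\medskip

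\noindent\textbf{Theorem B} (\ref{thm positive}) \textit{Let $X$ be a compact connected complex manifold such that $\dim Z-a(Z)\leq 2$ for every irreducible closed analytic subset $Z$ of $X$, including $X$ itself. Then $\real_X$ is an equivalence.}\medskip

This contains the algebraic case and the theorem of Bondal and Van den Bergh. It also covers every threefold with a non-constant meromorphic function, K\"ahler or not. By Theorem A, the bound $2$ cannot be replaced by $3$.

A compact K\"ahler manifold is called \textit{simple} if its very general point lies on no proper subvariety of positive dimension. In the first open dimension, this property decides the question.\medskip

\noindent\textbf{Theorem C} (\ref{thm threefolds}) \textit{For a compact connected K\"ahler threefold $X$, the following are equivalent.
\begin{enumerate}
\item The functor $\real_X$ is an equivalence.
\item $\Dc(X)$ is triangle equivalent to the bounded derived category of some exact category.
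\item $X$ is not bimeromorphic to the quotient of a sparse torus by a finite group.
\item $X$ is not simple.
\end{enumerate}}\medskip

Theorem C uses the classification of simple K\"ahler threefolds in \cite{CHP}. Theorems A and B do not. We make no claim to a classification in higher dimension, nor for non-K\"ahler threefolds of algebraic dimension zero.

\subsection{Structure of the paper}
\textbf{Section 2} fixes notation and recalls ind-coherent sheaves and realisation functors. In \textbf{Section 3} we construct $C_X$ and reduce its study to objects attached to generic points of subvarieties. \textbf{Section 4} proves Theorem A and \textbf{Section 5} proves Theorem B. These two sections depend on Section 3 but not on each other. They are combined in \textbf{Section 6}, which deals with threefolds. Sections 3 to 6 each open with a short summary.

\section{Preliminaries: ind-coherent sheaves and realisation functors}

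\subsection{Conventions and notation}
A \textbf{manifold} is a compact connected complex manifold, and a \textbf{subvariety} is an irreducible closed analytic subset with its reduced structure. Ideals are coherent ideal sheaves. We write $\fm_x$ for the ideal of a point $x$ and $k(x)$ for $\Oc/\fm_x$. A coherent sheaf on a manifold is \textbf{torsion} if its support is a proper subset. Cohomology sheaves are denoted by $\sH^i$, the derived dual of a complex $E$ by $E^\vee$, and the double dual of a sheaf $G$ by $G^{**}$. Functors are underived unless marked with $\LL$ or $\RR$.

We use resolution of singularities and the standard theory of coherent analytic sheaves without comment (see \cite{BaSt,GR}). On a compact complex space the category of coherent sheaves is noetherian. Moreover, a decreasing sequence of coherent sheaves whose stalk at each point is eventually zero is itself eventually zero. The Artin--Rees lemma therefore has the following global consequences, for an ideal $\fa$ and coherent sheaves $F$ and $G_0\subseteq G$.
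\begin{itemize}
\item[(AR1)] If $\fa G_0=0$, then $\fa^kG\cap G_0=0$ for $k\gg0$.
\item[(AR2)] For $i>0$ and each $k$, the map $\sTor_i(F,\Oc/\fa^l)\lxr\sTor_i(F,\Oc/\fa^k)$ is zero for $l\gg k$.
\end{itemize}

Let $f\colon Y\lxr B$ be a surjective holomorphic map of manifolds, of relative dimension $d$, and put $\omega_f=\omega_Y\otimes f^*\omega_B^{-1}$. Relative duality (\cite{RRV}) gives a natural isomorphism
\begin{equation}\label{duality}
(\RR f_*E)^\vee\cong \RR f_*(E^\vee\otimes\omega_f)[d]\qquad (E\in\Dc(Y)).
\end{equation}
When $B$ is a point this is Serre duality. Put $\sExt^i_f(F,G)=\sH^i\RR f_*(F^\vee\dt G)$. For coherent $F$ and $G$, this sheaf is generically dual to $\sExt_f^{d-i}(G,F\otimes\omega_f)$. In particular, it is torsion for $i>d$.

\subsection{Ind-coherent sheaves}
For a compact complex space $X$, let $\A(X)$ be the ind-completion of $\coh(X)$. It is a locally noetherian Grothendieck category. Since $X$ is compact, cohomology and higher direct images commute with filtered colimits, and $\A(X)$ is identified with the category of those $\Oc_X$-modules which are directed unions of coherent subsheaves. We say that an object of $\A(X)$ is torsion, or is supported on a given analytic subset, if all its coherent subsheaves are.

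Now let $X$ be a manifold. Then $\Dc(X)$ is the homotopy category of the stable $\infty$-category of perfect complexes on $X$. We denote by $\Dh(X)$ the homotopy category of its ind-completion. We need only the following standard properties (for the t-structure, see \cite[Proposition 2.13]{AGH}).
\begin{itemize}
\item The triangulated category $\Dh(X)$ is compactly generated, and its subcategory of compact objects is $\Dc(X)$. Every object is a filtered colimit of compact ones, and $\Hom(E,-)$ preserves filtered colimits when $E$ is compact.
\item The standard t-structure extends to a t-structure $(\Dh^{\leq0},\Dh^{\geq0})$ with heart $\A(X)$. Its aisle and coaisle are the ind-completions of the standard ones, and the truncations and the functors $\sH^i$ preserve filtered colimits and coproducts.
\item The functors $\LL f^*$, $\RR f_*$ and $E\dt-$, for $E$ compact, extend to functors preserving colimits. The extensions satisfy the same adjunctions, projection formula and bounds on cohomological amplitude.
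\end{itemize}
For $F$ coherent and $M$ in $\A(X)$, we write $\Ext^i(F,M)$ for $\Hom_{\Dh(X)}(F,M[i])$. It is the colimit of the groups $\Ext^i(F,G)$ over the coherent subsheaves $G$ of $M$.

If $n=\dim X$, then $\Hom(F,M)\cong\Hom(F,\tau^{\geq -n}\tau^{\leq0}M)$ for $F$ coherent and $M$ compact, and hence for every $M$. An object without cohomology is therefore zero, so the t-structure is nondegenerate.

\subsection{Realisation functors and cosilting objects}
The functor $\real_X$ is t-exact and is the identity on $\coh(X)$. In our setting the effaceability criterion for realisation functors reads as follows.

\begin{thm}\textnormal{\cite[Proposition 3.1.16]{BBD}, \cite[Theorem 3.11]{PV}}\label{coef}
The functor $\real_X$ is an equivalence if and only if, for all coherent sheaves $F$ and $G$ and all $i\geq2$, every class in $\Ext^i(F,G)$ is annihilated by some monomorphism of coherent sheaves $G\lxr G'$.
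\end{thm}

For an object $C$ of a triangulated category and a set of integers $\Lambda$, let ${}^{\perp_\Lambda}C$ consist of the objects $M$ with $\Hom(M,C[i])=0$ for all $i\in \Lambda$. Following \cite[Definition 4.1]{PV}, the object $C$ is \textbf{cosilting} if $({}^{\perp_{<0}}C,{}^{\perp_{>0}}C)$ is a t-structure and $C$ belongs to ${}^{\perp_{>0}}C$. It is \textbf{cotilting} if, in addition, the heart contains the class $\Prod(C)$ of summands of products of copies of $C$.

\section{The cosilting object of a compact complex manifold}
Throughout this section $X$ is a manifold. The section is laid out as follows.\medskip

\textbf{Subsection 3.1: Derived injective objects}
\begin{itemize}
\item We construct $C_X$ and show that it is cotilting exactly when $\real_X$ is an equivalence (Proposition \ref{cotilting}).
\item We bound the cohomology of $C_X$ when $\Dc(X)$ is a derived category in a controlled way (Lemma \ref{bounded}).
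\end{itemize}

\textbf{Subsection 3.2: Generic injective objects}
\begin{itemize}
\item We study the objects attached to the generic point (Lemmas \ref{permanence} and \ref{sections}) and show that those of the subvarieties of $X$ control $C_X$ (Proposition \ref{devissage}).
\end{itemize}

\subsection{Derived injective objects}

\begin{defn}
An object $J$ of $\Dh(X)$ is \textbf{derived injective} if $\Hom(F,J[i])=0$ for every coherent sheaf $F$ and every $i\neq0$.
\end{defn}

The next lemma is an instance of a well-known construction (see \cite{GLV,NSZ}).

\begin{lem}\label{derinj}
For each injective object $I$ of $\A(X)$ there is an object $J_I$ of $\Dh(X)$ with
\[
\Hom(-,J_I)\cong\Hom_{\A(X)}(\sH^0(-),I).
\]
It is derived injective, it lies in $\Dh^{\geq0}$, and $\sH^0(J_I)\cong I$. Every derived injective object $J$ is of this form. In particular, $\Hom(\Dh^{\geq1},J)=0$.
\end{lem}
\begin{proof}
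The functor on the right is cohomological and turns coproducts into products, so it is representable by Brown representability (\cite[Theorem 3.1]{Ne}). Evaluating it on shifts of coherent sheaves, on $\Dh^{\leq-1}$ and on $\A(X)$ gives the three stated properties.

Conversely, let $J$ be derived injective. The mapping space from any compact object of $\Dh^{\leq-1}$ to $J$ is contractible, so $J$ lies in $\Dh^{\geq0}$. Put $I=\sH^0(J)$. For coherent $F$, the truncation triangle embeds $\Ext^1(F,I)$ in $\Hom(F,J[1])=0$. Thus $I$ is injective by Baer's criterion. The identity of $I$ corresponds to a map $J\lxr J_I$. This map induces a bijection on $\Hom(F,-[i])$ for all coherent $F$ and all $i$, so it is an isomorphism.
\end{proof}

\begin{lem}\label{bounded}
Let $\E$ be an exact category and $\phi\colon\Db(\E)\lxr\Dc(X)$ an essentially surjective triangle functor. Suppose that all objects of $\phi(\E)$ have cohomology in degrees $[-c,c]$, for a fixed $c\geq0$. Then every derived injective object lies in $\Dh^{\leq 2c}$.
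\end{lem}
\begin{proof}
Let $J$ be derived injective. As $J$ is a filtered colimit of compact objects, it suffices to show that every map $u\colon\phi(B)\lxr J$, with $B$ a bounded complex over $\E$, induces zero on $\sH^i$ for $i>2c$. The stupid truncations of $B$ give a triangle
\[
\phi(\sigma^{>c}B)\lxr\phi(B)\lxr\phi(\sigma^{\leq c}B)\lxr\phi(\sigma^{>c}B)[1].
\]
Its first term lies in $\Dh^{\geq1}$, so $u$ factors through the third term by Lemma \ref{derinj}. The third term lies in $\Dh^{\leq2c}$.
\end{proof}

Fix an injective cogenerator $I_X$ of $\A(X)$ and put $C_X=J_{I_X}$. The following is the counterpart of \cite[Proposition 5.1]{PV} for the compact objects of $\Dh(X)$. That (iii) implies (i) is a general fact about realisation functors (\cite{CHZ}).

\begin{prop}\label{cotilting}
The object $C_X$ is cosilting and its t-structure is $(\Dh^{\leq0},\Dh^{\geq0})$. Moreover, the following are equivalent.
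\begin{enumerate}
\item $\real_X$ is an equivalence.
\item $\real_X$ is full.
\item $\real_X$ is essentially surjective.
\item Every derived injective object lies in $\A(X)$.
\item $C_X$ is cotilting.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\Hom(M,C_X[i])=0$ if and only if $\sH^{-i}(M)=0$. Since the t-structure is nondegenerate, the first assertion follows.

(i)$\Longrightarrow$(ii)$\Longrightarrow$(iii): The essential image of a full triangle functor is a triangulated subcategory, and here it contains $\coh(X)$.

(iii)$\Longrightarrow$(iv): Apply Lemma \ref{bounded} with $c=0$.

(iv)$\Longrightarrow$(i): Embed a coherent sheaf $G$ in an injective object $I$ of $\A(X)$. By assumption $I\cong J_I$, so $\Ext^i(F,I)=0$ for $i>0$. Any class in $\Ext^i(F,G)$ therefore dies in a coherent subsheaf of $I$ containing $G$, and Theorem \ref{coef} applies.

(iv)$\Longleftrightarrow$(v): By its defining property, the assignment $I\mapsto J_I$ preserves products. Hence $\Prod(C_X)$ is the class of all derived injective objects.
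\end{proof}

\subsection{Generic injective objects}

\begin{defn}
An object $J$ of $\Dh(X)$ is \textbf{generic injective} if $\Hom(E,J)=0$ for every $E$ in $\Dc(X)$ such that $\sH^0(E)$ is torsion.
\end{defn}

By Lemma \ref{derinj}, these are the objects $J_I$ with $I$ injective and torsion-free. For example, $I$ can be the injective hull of $\Oc_X$ in $\A(X)$.

\begin{lem}\label{permanence}
Let $J$ be a generic injective object on $X$.
\begin{enumerate}
\item If $P$ lies in $\Dc(X)$ and $\sH^i(P)$ is torsion for all $i\neq0$, then $P\dt J$ is generic injective. If $\sH^0(P)$ is torsion as well, then $P\dt J=0$.
\item If $f\colon X\lxr Y$ is a surjective map of manifolds, then $\RR f_*J$ is generic injective.
\item If $p\colon X'\lxr X$ is a surjective generically finite map of manifolds, then $\LL p^*J$ is generic injective.
\end{enumerate}
\end{lem}
\begin{proof}
For compact $E$, adjunction and the projection formula give
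\begin{gather*}
\Hom(E,P\dt J)\cong\Hom(E\dt P^\vee,J),\qquad \Hom(E,\RR f_*J)\cong\Hom(\LL f^*E,J),\\
\Hom(E,\LL p^*J)\cong\Hom\big((\RR p_*(E^\vee))^\vee,J\big).
\end{gather*}
Outside proper analytic subsets, all cohomology sheaves of $E$ and $P$ are locally free and $p$ is a finite covering. Hence, if $\sH^0(E)$ is torsion, so is $\sH^0$ of each of the three sources on the right. If all the cohomology of $P$ is torsion, then $\sH^0(E\dt P^\vee)$ is torsion for every $E$.
\end{proof}

We will use two consequences of (i). The map $J\lxr J(D)$ is an isomorphism for every effective divisor $D$. If $J$ lies in $\A(X)$, then $\fa J=J$ for every non-zero ideal $\fa$.

\begin{lem}\label{sections}
Let $J$ be generic injective, $\fa$ an ideal and $m$ an integer. Let $V$ be a coherent sheaf with a monomorphism $s\colon\Oc_X\lxr V$ whose image lies in $\fa V$. Suppose that $V$ is locally free or that $J$ lies in $\Dh^{\leq m}$. Then no non-zero subsheaf of $\sH^m(J)$ is annihilated by $\fa$.
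\end{lem}
\begin{proof}
Let $Q$ be the cokernel of $s$. By Lemma \ref{permanence}(i), the object $(Q\dt J)[-1]$ lies in $\Dh^{\geq1}$, so it has no non-zero map to $J$. Hence $J\lxr V\dt J$ is a split monomorphism. Under either assumption $\sH^m(V\dt J)=V\otimes\sH^m(J)$, so $s\otimes 1$ is injective on $\sH^m(J)$. But $s\otimes1$ vanishes on every subsheaf annihilated by $\fa$.
\end{proof}

\begin{defn}
A subvariety $Z$ of $X$ is \textbf{admissible} if there are a manifold $Y$ and a holomorphic map $\nu\colon Y\lxr X$, bimeromorphic onto $Z$, such that $\RR\nu_*W$ lies in $\A(X)$ for every generic injective object $W$ on $Y$.
\end{defn}

\begin{prop}\label{devissage}
If every subvariety of $X$ is admissible, then $\real_X$ is an equivalence.
\end{prop}
\begin{proof}
We verify condition (iv) of Proposition \ref{cotilting}. Coproducts of derived injective objects are derived injective, and injective objects of $\A(X)$ are coproducts of indecomposable ones. So it suffices to treat $J=J_I$ with $I$ indecomposable.

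Choose a non-zero coherent subsheaf $G_0$ of $I$ whose annihilator $\fa$ is maximal. Then $\fa$ is prime, so it is the ideal of a subvariety $Z$. Every non-zero subsheaf of $I$ meets $G_0$. Together with the maximality of $\fa$ and with (AR1), this gives two facts.
\begin{itemize}
\item[(a)] No non-zero subsheaf of $I$ is supported on a proper analytic subset of $Z$.
\item[(b)] Every coherent subsheaf of $I$ is annihilated by a power of $\fa$.
\end{itemize}

The objects $J_k=(\Oc_X/\fa^k)^\vee\dt J$ form a sequence with compatible maps to $J$. For coherent $F$ we have
\[
\Hom(F,J_k[i])\cong\Hom_{\A(X)}(\sTor_i(F,\Oc_X/\fa^k),I).
\]
The colimit over $k$ is zero for $i\neq0$ by (AR2), and it is $\Hom(F,I)$ for $i=0$ by (b). Thus $J$ is the homotopy colimit of the $J_k$. Each $J_k$ is a finite extension of objects $M^\vee\dt J$, where $M=\fa^j/\fa^{j+1}$ is a coherent $\Oc_Z$-module. It remains to show that these lie in $\A(X)$.

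Let $\nu\colon Y\lxr X$ exhibit $Z$ as admissible. By Brown representability there is an object $W$ of $\Dh(Y)$ with
\[
\Hom(-,W)\cong\Hom(\RR\nu_*(-\dt\nu^*M),J).
\]
Over a dense Zariski open subset of $Z$, the map $\nu$ is an isomorphism and $M$ is locally free. So, if $E$ is compact and $\sH^0(E)$ is torsion, then $\sH^0\RR\nu_*(E\dt\nu^*M)$ is supported on a proper analytic subset of $Z$. By (a), $W$ is generic injective.

Adjunction and the projection formula give $\RR\nu_*W\cong(\RR\nu_*\nu^*M)^\vee\dt J$. The cone $N$ of $M\lxr\RR\nu_*\nu^*M$ is supported on a proper analytic subset of $Z$. By (a) we have $\Hom(E\dt N,J)=0$ for all compact $E$, that is, $N^\vee\dt J=0$. Therefore $M^\vee\dt J\cong\RR\nu_*W$, which lies in $\A(X)$.
\end{proof}

\section{Sparse tori and unbounded cosilting objects}
This section contains the counterexamples.\medskip

\textbf{Subsection 4.1: Generic injective objects on sparse tori}
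\begin{itemize}
\item We describe the reflexive sheaves on a sparse torus (Lemma \ref{reflexive}) and deduce that its non-zero generic injective objects are unbounded (Proposition \ref{unbounded}).
\end{itemize}

\textbf{Subsection 4.2: Categories which are not derived categories}
\begin{itemize}
\item We prove Theorem A and exhibit a complex which cannot be represented by coherent sheaves (Example \ref{explicit}).
\end{itemize}

\subsection{Generic injective objects on sparse tori}

\begin{defn}\label{def sparse}
A complex torus $T$ of dimension $n\geq3$ is \textbf{sparse} if all its proper analytic subsets are finite and one of the following holds:
\begin{itemize}
\item $n=3$;
\item there is a K\"ahler class $\omega$ with $\alpha\cdot\omega^{n-2}=0$ for every rational class $\alpha$ of type $(2,2)$.
\end{itemize}
\end{defn}

A very general torus of dimension $n\geq3$ has no non-zero rational classes of type $(j,j)$ for $0<j<n$, so it is sparse. The argument for the next lemma follows \cite[Appendix]{Vo} (see also \cite{Ve}). The last step of the proof is added to cover all sparse tori of dimension three.

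\begin{lem}\label{reflexive}
On a sparse torus $T$ every reflexive coherent sheaf is locally free, and every monomorphism of locally free sheaves splits locally.
\end{lem}
\begin{proof}
Consider an exact sequence $0\to V\to F\to Q\to0$ with $V$ locally free and $F$ reflexive. At each point, $V$ has depth $n\geq3$ and $F$ has depth at least $2$, so $Q$ has depth at least $2$. Since $Q$ is locally free outside a finite set, it is reflexive. Hence the second assertion follows from the first.

We prove the first by induction on the rank $r$ of a reflexive sheaf $F$. Suppose that $F$ has a non-zero subsheaf of smaller rank, and let $V\subseteq F$ be its double dual. By induction $V$ is locally free. Then $F/V$ is reflexive, hence locally free by induction, and so $F$ is locally free.

Otherwise $F$ is stable with respect to every K\"ahler class $\omega$. Put $\Delta=2rc_2(F)-(r-1)c_1(F)^2$, a rational class of type $(2,2)$. For a stable reflexive sheaf, the theorem of Bando and Siu (\cite[Theorem 3 and Corollary 3]{BS}) states that $\Delta\cdot\omega^{n-2}\geq0$, and that equality forces $F$ to be locally free. This settles the second case of Definition \ref{def sparse}.

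If $n=3$, write $T=U/\Gamma$. The Poincar\'e dual of $\Delta$ is an element $\delta$ of $\bigwedge^2\Gamma_{\mathbb Q}$ which is invariant under the complex structure. It pairs non-negatively with all K\"ahler classes, so it is semidefinite. The smallest real subspace $U'$ of $U$ with $\delta\in\bigwedge^2U'$ is both rational and complex, and therefore defines a subtorus. On $U'$ the element $\delta$ is nondegenerate, and its inverse is, up to sign, a rational K\"ahler class. The subtorus is thus an abelian variety. Since $T$ contains no curve, we get $U'=0$ and $\Delta=0$.
\end{proof}

\begin{prop}\label{unbounded}
On a sparse torus $T$, a non-zero generic injective object has non-zero cohomology in arbitrarily high degrees.
\end{prop}
\begin{proof}
Let $n=\dim T$. For $N$ in $\Dh(T)$ put
\[
H^i_\eta(N)=\varinjlim_{\fa}\Hom(\fa,N[i]),
\]
where $\fa$ runs over the non-zero ideals. This is a cohomological functor preserving filtered colimits. Every non-zero ideal has finite colength, so for coherent $G$ there is a natural long exact sequence involving local cohomology,
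\begin{equation}\label{local}
\cdots\lxr H^{i-1}_\eta(G)\lxr\bigoplus_{x\in T}H^i_{\fm_x}(G_x)\lxr H^i(T,G)\lxr H^i_\eta(G)\lxr\cdots.
\end{equation}
We make three claims about an object $M$ of $\A(T)$.

(a) \textit{If $M$ is torsion, then $H^i_\eta(M)=0$ for all $i$.} A coherent torsion sheaf has finite length, so this follows from \eqref{local}.

(b) \textit{$H^i_\eta(M)=0$ for $i\geq n$.} We may assume that $M$ is coherent and $i=n$. The space $\Ext^n(\fa,M)$ is dual to $\Hom(M,\fa)$. The subspaces $\Hom(M,\fm_x^k)$ of the finite-dimensional space $\Hom(M,\Oc_T)$ have zero intersection, so $\Hom(M,\fa)=0$ for all sufficiently small $\fa$.

(c) \textit{If $M$ is not torsion, then $H^{n-1}_\eta(M)\neq0$.} By (a) we may assume that $M$ is torsion-free. By (a) again, $H^{n-1}_\eta(M)$ is the colimit of the groups $H^{n-1}_\eta(G^{**})$ over the coherent subsheaves $G$ of $M$. Fix such a $G\neq0$ and put $V=G^{**}$, a vector bundle. The space $\bigoplus_xH^n_{\fm_x}(V_x)$ is infinite-dimensional, while $H^n(T,V)$ is not. By \eqref{local}, some $\alpha\in H^{n-1}_\eta(V)$ has non-zero image in $\bigoplus_xH^n_{\fm_x}(V_x)$. For $G\subseteq G'\subseteq M$ the monomorphism $V\lxr G'^{**}$ splits locally by Lemma \ref{reflexive}, so it is injective on local cohomology. Hence $\alpha$ survives in the colimit.

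Suppose now that $J$ is a non-zero generic injective object with bounded cohomology. Since $\sH^0(J)$ is non-zero and torsion-free, there is a largest $g\geq0$ such that $\sH^g(J)$ is not torsion. By (a), the functors $H^i_\eta$ vanish on $\tau^{>g}J$. By (b), they vanish on $\tau^{<g}J$ for $i\geq g+n-1$. Therefore
\[
H^{g+n-1}_\eta(J)\cong H_\eta^{n-1}(\sH^g(J)),
\]
which is non-zero by (c). But $J$ is derived injective and $g+n-1>0$, so the left-hand side is zero.
\end{proof}

\subsection{Categories which are not derived categories}

\begin{thm}\label{thm negative}
Let $X$ and $X'$ be manifolds and $T$ a sparse torus. Let $p\colon X'\lxr X$ and $q\colon X'\lxr T$ be surjective holomorphic maps, with $p$ generically finite.
\begin{enumerate}
\item The functor $\real_X$ is neither full nor essentially surjective.
\item If $q$ is projective, then there is no exact category $\E$ such that $\Dc(X)$ is triangle equivalent to $\Db(\E)$.
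\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $I$ be the injective hull of $\Oc_X$ in $\A(X)$ and put $J=J_I$. By Lemma \ref{permanence}, the object $\RR q_*\LL p^*J$ is generic injective on $T$. We have
\[
\Hom(\Oc_T,\RR q_*\LL p^*J)\cong\Hom_{\A(X)}\big(\sH^0((\RR p_*\Oc_{X'})^\vee),I\big).
\]
This group is non-zero, because the dual of $\Oc_X\lxr\RR p_*\Oc_{X'}$ is generically surjective on $\sH^0$. By Proposition \ref{unbounded}, $\RR q_*\LL p^*J$ is unbounded. Both functors have finite amplitude, so $J$ is unbounded. Now apply Proposition \ref{cotilting}.

(ii) Suppose that $\Db(\E)\simeq\Dc(X)$, and identify $\E$ with its image. We will show that the objects $B$ of $\E$ have cohomology in a fixed interval. Lemma \ref{bounded} then contradicts the unboundedness of $J$.

There are no morphisms of negative degree between objects of $\E$, and every object $P$ of $\Dc(X)$ is a finite extension of shifts of objects of $\E$. Hence $\Hom(P,B[i])$ and $\Hom(B,P[i])$ vanish for $i\ll0$, uniformly in $B$. By Serre duality, $\Hom(P,B[i])$ vanishes for $|i|\gg0$, uniformly in $B$.

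Since $q$ is projective and $T$ is compact, there are a line bundle $L$ on $X'$ and an integer $N$ with the following property. Over small open subsets $U$ of $T$, the map $q$ factors through a closed embedding in $U\times\PP^N$ under which $\Oc(1)$ restricts to $L$. Define
\[
\Psi\colon\Dc(X)\lxr\Dc(T),\qquad\Psi(B)=\bigoplus_{j=0}^N\RR q_*(\LL p^*B\otimes L^{-j}).
\]
This functor has a left adjoint, by the formulas in the proof of Lemma \ref{permanence}. So for each $P$ in $\Dc(T)$ there is an integer $c(P)\geq0$ with
\[
\Hom(P,\Psi(B)[i])=0\quad\text{for all $B$ in $\E$ and all $|i|>c(P)$.}
\]

As $T$ is uncountable, there is an integer $c$ such that $c(k(t))\leq c$ for infinitely many points $t$. Given $B$, choose one of these points at which all cohomology sheaves of $\Psi(B)$ are locally free. With $n=\dim T$, we then have
\[
\Hom(k(t),\Psi(B)[i])\cong\sH^{i-n}(\Psi(B))\otimes k(t).
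\]
Hence $\sH^j(\Psi(B))$ is torsion, and so of finite length, for $|j|>c+n$. In the hypercohomology spectral sequence of $\Psi(B)$, all differentials leaving $H^0(T,\sH^j(\Psi(B)))$ therefore vanish when $|j|>c+2n$. For such $j$, this space is a quotient of $\Hom(\Oc_T,\Psi(B)[j])$. It follows that $\sH^j(\Psi(B))=0$ for $|j|>\max(c+2n,c(\Oc_T))$.

Beilinson's resolution of the diagonal of $\PP^N$ (\cite{Be}) shows that, over each $U$ as above, the direct image of $\LL p^*B$ in $U\times\PP^N$ is an iterated extension of the objects
\[
\RR q_*(\LL p^*B\otimes L^{-j})|_U\boxtimes\Omega^j_{\PP^N}(j)[j],\qquad 0\leq j\leq N.
\]
So the cohomology of $\LL p^*B$ lies in an interval independent of $B$, and the same is true of its derived fibres at points. Since $p$ is surjective, these include all the derived fibres of $B$. Taking minimal free resolutions of the stalks, we see that the cohomology of $B$ lies in an interval independent of $B$.
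\end{proof}

\begin{exam}\label{kummer}
Let $T$ be sparse. Both parts of the theorem apply to $T\times\PP^m$ for every $m\geq0$. They also apply to every manifold $X$ bimeromorphic to a quotient of $T$ by a finite group. Indeed, the meromorphic map from $T$ to $X$ becomes holomorphic after a sequence of blow-ups $q\colon X'\lxr T$.
\end{exam}

\begin{exam}\label{explicit}
On a sparse torus $T$ of dimension $n$, the failure can be seen on specific objects. Let $x$ be a point. We claim that
\[
\Hom_{\Db(\coh(T))}(k(x),V[i])=0\quad\text{for all $i$ and all vector bundles $V$.}
\]
This is clear for $i\leq0$. A Yoneda class of degree $i>0$ is annihilated by a monomorphism $V\lxr G$, and hence by the monomorphism $V\lxr G^{**}$. The class thus comes from a class of degree $i-1$ with values in $G^{**}/V$, which is a vector bundle by Lemma \ref{reflexive}. The claim follows by induction.

By Serre duality, on the other hand, there is a non-zero map $k(x)\lxr\Oc_T[n]$ in $\Dc(T)$. This map can be recovered from the truncation triangle of its cone. Since $\real_T$ is t-exact, the cone is not quasi-isomorphic to any complex of coherent sheaves.

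The functor $\real_T$ is not faithful either. A generator of $H^n(T,\Oc_T)$ is a product of classes of degree one, so it is the image of a Yoneda class. By the claim, this Yoneda class has non-zero restriction to $\fm_x$. But $\Ext^n(\fm_x,\Oc_T)$ is dual to $\Hom(\Oc_T,\fm_x)=0$.
\end{exam}

\section{Fibrations by surfaces and cotilting objects}
We turn to the positive results.\medskip

\textbf{Subsection 5.1: Generic fibres of dimension two}
\begin{itemize}
\item We show that generic injective objects are sheaves on any manifold fibred by surfaces over a projective space (Proposition \ref{reldim2}).
\end{itemize}

\textbf{Subsection 5.2: Singular subvarieties}
\begin{itemize}
\item We show that these sheaves have no higher direct images under bimeromorphic maps over the base (Proposition \ref{vanishing}), and we deduce Theorem B.
\end{itemize}

\subsection{Generic fibres of dimension two}
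Let $B=\PP^b$, with $b\geq0$, and let $K$ be its function field. Consider a compact complex space $Z$ with a holomorphic map $g\colon Z\lxr B$. An analytic subset of $Z$ is \textbf{vertical} if it does not map onto $B$, and a coherent sheaf is vertical if its support is. For an effective divisor $D$ on $B$ write $M(D)=M\otimes g^*\Oc_B(D)$, and put
\[
M_K=\varinjlim_DM(D).
\]
This is an exact functor on $\A(Z)$, and a coherent sheaf $G$ is vertical if and only if $G_K=0$. We call $M$ \textbf{local} if all the maps $M\lxr M(D)$ are isomorphisms. Each $M_K$ is local, and a local object is the directed union of the $G_K$ with $G$ a coherent subsheaf. Local objects are closed under kernels, cokernels and higher direct images along maps over $B$.

For coherent $G$, Serre vanishing and GAGA on $B$ identify $H^i(Z,G_K)$ with the generic fibre of the coherent sheaf $R^ig_*G$. In particular, it is a finite-dimensional vector space over $K$.

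\begin{prop}\label{reldim2}
Let $Y$ be a manifold of dimension $b+2$ and $f\colon Y\lxr B$ a surjective holomorphic map. Then every generic injective object on $Y$ lies in $\A(Y)$.
\end{prop}
\begin{proof}
Let $\C$ be the Serre quotient of $\coh(Y)$ by the vertical sheaves. It is a noetherian abelian category. For coherent $F$ and $G$ put
\[
\Ext^i_K(F,G)=\Ext^i(F,G_K),
\]
which is the generic fibre of $\sExt^i_f(F,G)$. These finite-dimensional $K$-vector spaces vanish if $F$ or $G$ is vertical. So they define functors on $\C$, with long exact sequences in both variables, and $\Ext^0_K=\Hom_\C$. By \eqref{duality} there are natural isomorphisms
\begin{equation}\label{Kduality}
\Hom_K(\Ext^i_K(F,G),K)\cong\Ext_K^{2-i}(G,F\otimes\omega_f).
\end{equation}

Let $J$ be generic injective and put $I=\sH^0(J)$. By Lemma \ref{derinj}, it suffices to show that $I$ is derived injective. Since $I$ is local, $\Ext^i(F,I)$ is the colimit of the spaces $\Ext^i_K(F,G)$ over the coherent subsheaves $G$ of $I$. It vanishes for $i\geq3$ by \eqref{Kduality}, and for $i=1$ because $I$ is injective. We assume that $\Ext^2(F,I)\neq0$ for some $F$, and derive a contradiction.

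By \eqref{Kduality}, a non-zero linear form on $\Ext^2(F,I)$ is a compatible family of morphisms $G\lxr F\otimes\omega_f$ in $\C$, not all zero. As $\C$ is noetherian, their images have a largest member, and this member has a simple quotient $H$. We obtain a compatible family $\varphi_G\colon G\lxr H$. Fix $G$ such that $\psi=\varphi_G$ is an epimorphism.

For every coherent $F'$, the map $\Ext^1_K(F',G)\lxr\Ext^1_K(F',H)$ induced by $\psi$ factors through $\Ext^1(F',I)=0$. By \eqref{Kduality}, the map $\Ext^1_K(H,F'')\lxr\Ext^1_K(G,F'')$ is then zero for every $F''$. Therefore:
\begin{equation}\label{lift}
\text{$\psi$ factors through every epimorphism onto $H$ in $\C$.}
\end{equation}

Let $Z$ be minimal among the non-vertical subvarieties contained in the support of $H$, and let $\fa$ be its ideal. The quotient $H/\fa H$ is non-zero in $\C$, hence isomorphic to $H$. So we may assume that $H$ is an $\Oc_Z$-module with support $Z$. The codimension of $Z$ is at most two, and we exclude each value in turn.\smallskip

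\textit{Codimension one.} The map $I\lxr I(Z)$ is an isomorphism, so $I=\fa I$. Thus $G\subseteq\fa G'$ for some coherent $G'\subseteq I$. Since $\varphi_{G'}$ vanishes on $\fa G'$, we get $\psi=0$, a contradiction.\smallskip

\textit{Codimension two.} Here $Z$ is generically finite over $B$. For each $k$ the sheaf $\sHom(\fa^k,H)$ has support $Z$, so $\Hom_\C(\fa^k,H)\neq0$. A non-zero morphism to $H$ is an epimorphism, and \eqref{lift} gives $\Hom_\C(G,\fa^k)\neq0$. These spaces form a decreasing chain in the finite-dimensional space $\Hom_\C(G,\Oc_Y)$, so they contain a common non-zero element. Represent it by a map $u\colon G\lxr\Oc_Y(D)$.

For each $k$, the image of $u$ in $(\Oc_Y/\fa^k)(D)$ is vertical. Near a smooth point $z$ of $Z$, the sheaf $\Oc_Y/\fa^k$ is filtered by free $\Oc_Z$-modules, so this image vanishes at $z$. By Krull's intersection theorem, $u$ vanishes on the stalk at $z$. As its target is a line bundle, $u=0$, a contradiction.\smallskip

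\textit{Codimension zero.} Now every proper analytic subset of $Y$ is vertical. So every coherent sheaf is locally free outside a vertical subset, and its length in $\C$ is at most its rank. Call an epimorphism $P\lxr H$ \textit{essential} if no proper subobject of $P$ maps onto $H$. In that case $P$ is a quotient of $G$, by \eqref{lift}. We may therefore choose an essential epimorphism $P\lxr H$ with $P$ of maximal length.

We claim that every epimorphism $P'\lxr P$ splits. Let $P''$ be a minimal subobject of $P'$ mapping onto $H$. Then $P''\lxr H$ is essential and $P''\lxr P$ is an epimorphism. By maximality of the length it is an isomorphism, which proves the claim.

Consequently $\Ext^1_K(P,-)=0$. For a coherent sheaf $F$, the map $P\dt F\lxr P\otimes F$ is an isomorphism outside a vertical subset, so $\sH^1\RR f_*(P^\vee\dt P\dt F)$ is torsion. The composite of the unit and the trace, $\Oc_Y\lxr P^\vee\dt P\lxr\Oc_Y$, is multiplication by the rank of $P$, which is non-zero. Hence $R^1f_*F$ is torsion for every coherent $F$.

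Take $F=\Oc_Y\oplus\Omega^1_{Y/B}$. By generic base change, a connected component $S$ of a general fibre of $f$ is a smooth compact surface with $H^1(S,\Oc_S)=0=H^1(S,\Omega^1_S)$. The first equality gives $b_1(S)=0$, so $S$ is K\"ahler (\cite[Chapter IV]{BHPV}). This contradicts the second equality.
\end{proof}

\begin{rem}
For $b=0$ the proposition also follows from \cite[Proposition 5.2.1]{BV} and Proposition \ref{cotilting}. The difficulty for $b>0$ is that $f$ may have no multisection, so that the generic fibre has no points. The argument in the last case is modelled on Sullivan's theorem that, in characteristic zero, an affine group scheme with a non-zero integral is linearly reductive (\cite{Su}).
\end{rem}

\subsection{Singular subvarieties}

\begin{prop}\label{vanishing}
Let $f\colon Y\lxr B$ be as in Proposition \ref{reldim2}. Let $\mu\colon Y\lxr Z$ be a holomorphic map over $B$ to a compact complex space, bimeromorphic onto its image. Then $R^i\mu_*J=0$ for all $i>0$ and every generic injective object $J$ on $Y$.
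\end{prop}
\begin{proof}
Finite direct images are exact, so we may replace $Z$ by the normalisation of the image of $\mu$. Then $\mu$ has connected fibres. Let $\Sigma\subseteq Z$ be the locus over which the fibres have positive dimension, and let $\fa$ be its ideal. Since $\dim\mu^{-1}(\Sigma)\leq b+1$, we have $\dim\Sigma\leq b$, and the locus over which the fibres have dimension at least two is vertical. Every non-vertical component of $\mu^{-1}(\Sigma)$ has dimension $b+1$. Let $E$ be the divisor formed by these components. We record two observations.
\begin{itemize}
\item[(a)] If $M$ is local, then $R^i\mu_*M=0$ for $i\geq2$, and $R^1\mu_*M$ is supported on $\Sigma$. Indeed, for $i\geq2$ the sheaf $R^i\mu_*M$ is local and is a filtered colimit of coherent sheaves supported on a fixed vertical subset. The same argument works over an open subset $U$ of $Z$, for any local filtered colimit of coherent sheaves on $\mu^{-1}(U)$.
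\item[(b)] On local objects supported on $\Sigma$, the functors $H^i(Z,-)$ vanish for $i>0$, and $H^0(Z,-)$ is exact and detects non-zero objects. This holds because the general fibre of $\Sigma\lxr B$ is finite.
\end{itemize}

The object $J$ is local, so by (a) it remains to show that $Q=R^1\mu_*J$ is zero. Let $G$ be a coherent subsheaf of $J$ and put
\[
M=\varinjlim_kG(kE)_K,\qquad N=R^1\mu_*M.
\]
Since $J\cong J(E)$, the inclusion of $G$ extends to a map $M\lxr J$. Let $N'$ be the image of the induced map $N\lxr Q$. As $G$ is arbitrary, it suffices to prove that $N'=0$.

We first show that $\fa N=N$. Let $x_1,\dots,x_r$ generate $\fa$ on an open subset of $Z$. Their common zeros in $Y$ lie in the union of $E$ and the pullback of a divisor on $B$. Local equations of both act invertibly on $M$. Hence $(x_1,\dots,x_r)\colon M^r\lxr M$ is surjective. By (a), $R^2\mu_*$ vanishes on its kernel, so the induced map $N^r\lxr N$ is surjective. Thus $\fa N=N$, and also $\fa N'=N'$.

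Next we show that $H^0(Z,N')$ is finite-dimensional over $K$. Since $H^1(Y,J)=0$, the differential
\[
H^0(Z,Q)\lxr H^2(Z,\mu_*J)
\]
of the Leray spectral sequence is injective. By (b), $H^0(Z,N')$ is the image of $H^0(Z,N)$ in $H^0(Z,Q)$. By naturality of the differential, it embeds in the image of $H^2(Z,\mu_*M)$. The monomorphism $(\mu_*G)_K\lxr\mu_*M$ has a cokernel which is local and supported on $\Sigma$. By (b), $H^2(Z,\mu_*M)$ is isomorphic to $H^2(Z,(\mu_*G)_K)$, which is finite-dimensional.

Using (b) once more, we conclude that $N'=G'_K$ for a coherent sheaf $G'$ supported on $\Sigma$. So a power of $\fa$ annihilates $N'$. Since $\fa N'=N'$, we obtain $N'=0$.
\end{proof}

\begin{cor}\label{admissible}
A subvariety $Z$ of a manifold $X$ is admissible if $\dim Z-a(Z)\leq2$.
\end{cor}
\begin{proof}
If $\dim Z\leq1$, let $\nu\colon Y\lxr X$ be given by the normalisation of $Z$. On $Y$ the functors $\Ext^i$ vanish for $i\geq2$, so derived injective objects lie in $\A(Y)$. As $\nu$ is finite, $Z$ is admissible.

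Otherwise put $b=\dim Z-2$. Since $a(Z)\geq b$, there is a dominant meromorphic map from $Z$ to $B=\PP^b$. Choose a resolution $Y$ of $Z$ on which it becomes a holomorphic map $f$, and let $\nu\colon Y\lxr X$ be the induced map. Put $\mu=(\nu,f)\colon Y\lxr X\times B$. For $J$ generic injective on $Y$, Propositions \ref{reldim2} and \ref{vanishing} show that $\RR\mu_*J$ is a local object of $\A(X\times B)$.

Let $\pi\colon X\times B\lxr X$ be the projection. For coherent $G$ and $i>0$, relative Serre vanishing gives $R^i\pi_*(G(D))=0$ when $D$ has large degree. Hence $R^i\pi_*$ vanishes on local objects, and $\RR\nu_*J=\RR\pi_*\RR\mu_*J$ lies in $\A(X)$.
\end{proof}

\begin{thm}\label{thm positive}
Let $X$ be a manifold such that $\dim Z-a(Z)\leq2$ for every subvariety $Z$ of $X$. Then $C_X$ is cotilting and $\real_X$ is an equivalence.
\end{thm}
\begin{proof}
Combine Corollary \ref{admissible} with Propositions \ref{devissage} and \ref{cotilting}.
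\end{proof}

\begin{exam}
The theorem applies to every threefold $X$ with $a(X)\geq1$, for instance the twistor space of a K3 surface. In any dimension, it applies to a manifold with a holomorphic map to a projective variety all of whose fibres have dimension at most two. This includes every complex torus $X$ with $a(X)\geq\dim X-2$.
\end{exam}

\section{Derived categories of threefolds}
By Theorem \ref{thm positive}, the only threefolds left to consider are those of algebraic dimension zero.\medskip

\textbf{Subsection 6.1: Threefolds over surfaces}
\begin{itemize}
\item We show that $\real_X$ is an equivalence for every threefold which maps onto a normal surface (Proposition \ref{over surface}).
\end{itemize}

\textbf{Subsection 6.2: K\"ahler threefolds}
\begin{itemize}
\item We combine the preceding results with the structure theory of K\"ahler threefolds to prove Theorem C.
\end{itemize}

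\subsection{Threefolds over surfaces}
Let $S_0$ be a connected normal compact complex surface, and let $\rho\colon S\lxr S_0$ be a resolution which is an isomorphism over the smooth locus.

\begin{lem}\label{surface sections}
\begin{enumerate}
\item For each non-zero ideal $\fb$ on $S$ there are a vector bundle $V$ on $S$ and a monomorphism $\Oc_S\lxr V$ with image in $\fb V$.
\item For each singular point $\sigma$ of $S_0$ there are a coherent sheaf $V_0$ on $S_0$ and a monomorphism $\Oc_{S_0}\lxr V_0$ with image in $\fm_\sigma V_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I$ be the injective hull of $\Oc_S$ in $\A(S)$. By Proposition \ref{reldim2} with $b=0$, the sheaf $I$ is itself a generic injective object.

(i) We have $I=\fb I$, so $\Oc_S\subseteq\fb G$ for some coherent $G\subseteq I$. Take $V=G^{**}$, which is locally free since $S$ is a smooth surface.

(ii) Let $x_1,\dots,x_r$ generate $\fm_\sigma$ near $\sigma$, and consider their Koszul complex with coefficients in $I$. Its homology is annihilated by the $x_j$, and hence locally by a power of an equation of the curve $\rho^{-1}(\sigma)$. Such an equation acts invertibly on $I$, so the complex is exact. It is bounded, and its terms are $\rho_*$-acyclic by Proposition \ref{vanishing}. So it remains exact after applying $\rho_*$. This gives $\rho_*I=\fm_\sigma\rho_*I$, and we take $V_0=\rho_*G$ for a sufficiently large coherent $G\subseteq I$.
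\end{proof}

\begin{prop}\label{over surface}
Let $X$ be a manifold of dimension three with a surjective holomorphic map $g\colon X\lxr S_0$. Then $\real_X$ is an equivalence.
\end{prop}
\begin{proof}
Proper subvarieties of $X$ are admissible by Corollary \ref{admissible}. By Proposition \ref{devissage}, it suffices to show that every generic injective object $J$ on $X$ lies in $\A(X)$.

Choose a bimeromorphic map of manifolds $\pi\colon X'\lxr X$, an isomorphism over the preimage of the smooth locus of $S_0$, and a holomorphic map $f\colon X'\lxr S$ with $\rho f=g\pi$. The object $J'=\LL\pi^*J$ is generic injective by Lemma \ref{permanence}, and $\RR\pi_*J'\cong J$ by the projection formula.

We first prove that $J'$ lies in $\A(X')$. Suppose not. Let $m\geq1$ be minimal with $\sH^m(J')\neq0$, and choose a non-zero coherent subsheaf $F$ of $\sH^m(J')$. The object $W=\RR f_*(F^\vee\dt J')$ is generic injective on $S$ by Lemma \ref{permanence}, so $\sH^m(W)=0$ by Proposition \ref{reldim2}. Apply $\RR f_*(F^\vee\dt-)$ to the triangle
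\[
\sH^0(J')\lxr J'\lxr\tau^{\geq m}J'\lxr\sH^0(J')[1].
\]
We obtain a monomorphism
\[
f_*\sHom(F,\sH^m(J'))\lxr\sExt_f^{m+1}(F,\sH^0(J')).
\]
Its target is torsion, because $f$ has relative dimension one and $m+1\geq2$. So the inclusion of $F$, viewed as a section of the source, is annihilated by a non-zero ideal $\fb$ on $S$. This means that $\fb\Oc_{X'}$ annihilates $F$. That contradicts Lemma \ref{sections}, applied to $f^*V$ with $V$ as in Lemma \ref{surface sections}(i).

It follows that $J\cong\RR\pi_*J'$ is bounded, and that its cohomology in positive degrees is supported over the finitely many singular points of $S_0$. Suppose that its top cohomology lies in a degree $m>0$. Then $\sH^m(J)$ has a non-zero subsheaf annihilated by $\fm_\sigma\Oc_X$, for some singular point $\sigma$. Take $V_0$ as in Lemma \ref{surface sections}(ii). The induced map $\Oc_X\lxr g^*V_0$ is generically injective, hence injective, and its image lies in $\fm_\sigma g^*V_0$. Since $J$ lies in $\Dh^{\leq m}$, this again contradicts Lemma \ref{sections}.
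\end{proof}

\subsection{K\"ahler threefolds}
We need two results from the structure theory of compact K\"ahler manifolds. As usual, a \textit{very general} point is one outside a countable union of proper analytic subsets.

\begin{thm}\label{structure}
Let $X$ be a K\"ahler manifold.
\begin{enumerate}
\item \textnormal{\cite{Ca}} There is a dominant meromorphic map from $X$ to a compact variety $S$ whose fibre through a very general point $x$ consists of the points that can be joined to $x$ by a chain of compact curves. If $S$ is a point, then $X$ is projective.
\item \textnormal{\cite[Theorem 1.2]{CHP}} If $X$ is a simple threefold, then it is bimeromorphic to the quotient of a complex torus by a finite group.
\end{enumerate}
\end{thm}

Part (ii) is deduced from abundance for K\"ahler threefolds, for which see also \cite{DO}.

\begin{thm}\label{thm threefolds}
For a K\"ahler manifold $X$ of dimension three, the following are equivalent.
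\begin{enumerate}
\item The functor $\real_X$ is an equivalence.
\item $\Dc(X)$ is triangle equivalent to the bounded derived category of some exact category.
\item $X$ is not bimeromorphic to the quotient of a sparse torus by a finite group.
\item $X$ is not simple.
\end{enumerate}
\end{thm}
\begin{proof}
(i)$\Longrightarrow$(ii): Take the exact category $\coh(X)$.

(ii)$\Longrightarrow$(iii): This is Theorem \ref{thm negative}(ii), applied as in Example \ref{kummer}.

(iii)$\Longrightarrow$(iv): Suppose that $X$ is simple. By Theorem \ref{structure}(ii), it is bimeromorphic to a finite quotient of a torus $T$. If $T$ contained a curve or a surface, its translates would give a curve or a surface through the general point of $X$. So $T$ is sparse.

(iv)$\Longrightarrow$(i): By Theorem \ref{thm positive} we may assume that $a(X)=0$. Then $X$ contains only finitely many irreducible surfaces (\cite{FF}). Since $X$ is not simple, the union of its curves is not contained in any countable union of proper analytic subsets. The variety $S$ of Theorem \ref{structure}(i) therefore has dimension at most two. As $a(X)=0$, it is neither a point nor a curve, and it satisfies $a(S)=0$.

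We may replace $S$ by a smooth minimal model. Being dominated by a K\"ahler manifold, this surface is K\"ahler, so it is a torus or a K3 surface of algebraic dimension zero. It contains only finitely many irreducible curves, and their intersection matrix is negative definite (\cite{BHPV}). By Grauert's criterion they can be contracted. We obtain a dominant meromorphic map from $X$ to a normal surface $S_0$ which contains no curve.

Resolve this map by a sequence of blow-ups $X'\lxr X$. The fibres of $X'\lxr X$ are connected and projective, so any two points of a fibre are joined by a chain of curves. Hence each fibre is mapped to a point of $S_0$, and the map from $X$ to $S_0$ is holomorphic. Proposition \ref{over surface} now shows that $\real_X$ is an equivalence.
\end{proof}

\end{document}
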